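\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Tor}{\mathbb T}
\newcommand{\Dom}{\mathcal O}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\LL}{\mathcal L}
\newcommand{\h}{\mathrm H}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Navier--Stokes equations with a single shear noise]{The three-dimensional Navier--Stokes equations with a single shear noise: global well-posedness and the hydrostatic limit}
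\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that transport noise driven by one Brownian motion, along one fixed horizontal vector field depending only on the depth, prevents blow-up in the three-dimensional Navier--Stokes and Boussinesq equations. The noise acts on the velocity and does no work. We allow no-slip walls, rotation, external forces and a non-isothermal turbulent pressure. For a large constant intensity, the probability of blow-up is stretched exponentially small. If the intensity is a suitable power of a norm of the solution, then solutions are global almost surely, for data of any size. In a thin layer with isotropic viscosity a weak noise suffices, and the solutions approach those of the viscous primitive equations, whose horizontal viscosity is produced by the noise.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that a transport noise driven by a single Brownian motion prevents blow-up in the three-dimensional Navier--Stokes equations. Our starting point is the work of Agresti, Hieber, Hussein and Saal \cite{AHHS} on the stochastic primitive equations with non-isothermal turbulent pressure. That model is obtained from a stochastic Boussinesq system by a formal limit, in which the vertical acceleration disappears and the horizontal part of the noise becomes independent of the depth. As in the theorem of Cao and Titi \cite{CT}, the hydrostatic structure is what makes a global theory possible. Here we keep both the vertical acceleration and the depth dependence of the noise. It turns out that the latter yields global solutions of the full non-hydrostatic system.

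On the layer $\Dom=\Tor^2\times(0,h)$, where $\Tor=\R/2\pi\mathbb Z$, we consider
\begin{subequations}\label{eq:NS}
\begin{align}
\dd u&=\big[\nu\Delta u-(u\cdot\nabla)u-\nabla P-k_0\,e_3\times u-g\theta e_3+f\big]\dd t\\
&\quad+\big[a(\phi\cdot\nabla)u-\nabla\widetilde P_0\big]\circ\dd\beta-\big[\sigma\theta e_3+\nabla\widetilde P_1\big]\dd\widetilde\beta,\notag\\
\dd\theta&=\big[\nu\Delta\theta-(u\cdot\nabla)\theta+q\big]\dd t+a(\phi\cdot\nabla)\theta\circ\dd\beta,\\
\dv u&=0,\qquad (u,\theta)(0)=(u_0,\theta_0).
\end{align}
\end{subequations}
The unknowns are the velocity $u$, the temperature $\theta$, the pressure $P$ and the turbulent pressures $\widetilde P_0,\widetilde P_1$. The constants $\nu>0$ and $k_0,g,\sigma\in\R$ are given, $f$ is a force and $q$ is a heat source. The processes $\beta,\widetilde\beta$ are independent real Brownian motions, and $\circ$ denotes Stratonovich integration. The noise has intensity $a\ge0$ and profile
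\[
\phi=(\phi^1(x_3),\phi^2(x_3),0).
\]
On a set $\Gamma$, which is either the bottom $\{x_3=0\}$ or the whole of $\partial\Dom$, we impose
\begin{equation}\label{eq:BC}
u=0,\quad\theta=0.
\end{equation}
On $\partial\Dom\setminus\Gamma$ we impose $\partial_3u^1=\partial_3u^2=u^3=\partial_3\theta=0$. Periodic boundary conditions are treated in Remark \ref{r:periodic}.

For $\theta_0=q=k_0=0$, system \eqref{eq:NS} reduces to the Navier--Stokes equations with transport noise. In this case Theorems \ref{t:constant}--\ref{t:thin} below give the following.

\begin{theorem}[Simplified version]\label{t:intro}
Let $\theta_0=q=k_0=0$ and $\phi=(\cos x_3,\sin x_3,0)$. Let $u_0\in H^1$ be divergence free and tangent to $\partial\Dom$, and let $f\in L^\infty(\R_+;L^2)$. Denote by $\tau$ the lifetime of the strong solution. There is a universal exponent $m$ for which the following hold.
\begin{enumerate}
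\item If $a$ is a constant, large in terms of $u_0$ and $f$, then
\[
\Prob(\tau\le T)\le C(1+T)\exp\big(-c\,a^{1/(2m)}\big)\qquad\text{for all }T>0.
\]
If $f=0$ for $t\ge T$, the same bound holds for $\Prob(\tau<\infty)$.
\item If $a=\big(\|u\|_{L^2}^2+\|\nabla_\h u\|_{L^2}^2\big)^m$, then $\tau=\infty$ almost surely, whatever the size of $u_0$ and $f$.
\end{enumerate}
Moreover, in a layer of depth $\eps\ll1$ with viscosity $\eps^2$, a rapidly turning profile of any fixed amplitude gives global solutions, and these are close to solutions of the viscous primitive equations.
\end{theorem}

Strong solutions belong to the Ladyzhenskaya--Prodi--Serrin class $L^8_tL^4_x$, and on the torus they are as smooth as the data allow. They satisfy the \emph{deterministic} energy equality along every path, so the noise contains no hidden damping. In (2) the noise may also be switched off as long as the norm stays below any prescribed threshold.

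\subsection{Novelties and the main difficulty}
Transport noise moves energy to small scales, where the viscosity removes it. The same process increases the vorticity. Consequently the usual subcritical norms, such as that of $H^1$, grow at a rate which increases with $a$, and the guaranteed lifetime shrinks just as the dissipation is enhanced.

Our first observation is that for a shear $\phi(x_3)$ there is a subcritical norm which the noise conserves \emph{exactly}, namely
\[
\|u\|_{L^2}^2+\|\nabla_\h u\|_{L^2}^2 .
\]
It controls the nonlinearity although it contains no vertical derivative. The time it needs to double is therefore bounded below independently of $a$. Horizontal derivatives also respect the no-slip condition.

The second step is to show that, for large $a$, all horizontally non-constant modes are dissipated within that time. The turbulent pressure makes the noise operator nonlocal, and this operator does not preserve the no-slip condition. Hence one cannot change to coordinates moving with the noise. We show instead that the time average of $u\otimes u$ almost commutes with the noise operator, and that approximate eigenvectors of the latter concentrate on thin horizontal layers. The two facts are compatible only if the time average is small.

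\subsection{Comments on the literature}
Transport noise of the form used here goes back to Mikulevicius and Rozovskii \cite{MR}; see \cite{DP} for a derivation from a two-scale model. Flandoli and Luo \cite{FL} proved that a noise with many high Fourier modes prevents blow-up on the three-dimensional torus with high probability. Their noise transports the vorticity without stretching it, and so differs from the one in \eqref{eq:NS}. The method rests on a scaling limit of Galeati \cite{G} and was extended in \cite{FGL}. For noise acting on the velocity, Agresti \cite{A} obtained a result of this kind for the equations with a small hyperviscosity.

This area is developing quickly, and we claim no priority for the bare statement that some high-frequency noise regularizes the equations on the torus with high probability. To our knowledge, the following features are new: one Brownian motion with a fixed profile suffices; no-slip walls are allowed; a Brownian transport noise gives global existence with probability one; and the thin-layer limit of Theorem \ref{t:thin}. Almost sure results are known for superlinear multiplicative noise, see \cite{BMX,BFZ}, but such noise does not conserve energy.

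We borrow several ideas. The link between enhanced dissipation and the absence of eigenvectors is due to Constantin, Kiselev, Ryzhik and Zlato\v{s} \cite{CKRZ}. It was used against chemotactic blow-up in \cite{KX}, and shear flows were used for this purpose in \cite{BH}. Anisotropic spaces for the Navier--Stokes equations appear in \cite{I,CDGG}. Regularization by a large skew-symmetric term is familiar from rotating fluids \cite{BMN}.

The hydrostatic limit was justified in \cite{AG,LT}; see \cite{DMM} for stochastic models. In \cite{AG,LT} the horizontal viscosity is assumed from the outset to be much larger than the vertical one. In Theorem \ref{t:thin} the viscosity is isotropic. Its proof combines the scaling limit of \cite{G,FL} with a comparison argument in the spirit of \cite{LT}.

\subsection{Strategy and overview}
Local existence follows from the variational theory of \cite{AV}, applied in a space of tangential regularity. Global existence follows from one tail estimate, Proposition \ref{p:main}. The sections are arranged as follows.
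\begin{itemize}
\item Section \ref{s:phys}: physical background.
\item Section \ref{s:results}: statements of the results.
\item Section \ref{s:proofs}: proofs of the well-posedness results, given Proposition \ref{p:main}.
\item Section \ref{s:basic}: estimates which are independent of the transport noise.
\item Section \ref{s:inter}: dissipation of the horizontally non-constant modes.
\item Section \ref{s:tail}: proof of Proposition \ref{p:main}.
\item Section \ref{s:thin}: the hydrostatic limit.
\end{itemize}

\subsection{Notation}
The subscript $\h$ refers to the first two components or variables. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2$. Mixed spaces are written as $L^p_\h L^r_z$ or $L^r_zL^p_\h$, with the outer norm first. Except in Section \ref{s:thin}, constants $c,C>0$ depend only on $\nu,h,k_0,g,\sigma$ and $\phi$. They never depend on $a$ or on the data. We often use the following standard bound: if $M$ is a real continuous local martingale with $M_0=0$ and $[M]_\infty\le s$, then
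\begin{equation}\label{eq:mart}
\Prob\big(\sup_t|M_t|\ge\lambda\big)\le2e^{-\lambda^2/(2s)}.
\end{equation}

\section{Physical background}\label{s:phys}
This section is motivation only and is not used in the proofs.

Suppose that fluid particles move with velocity $u-a\phi\,\dot\beta$, where the second term represents an unresolved current. Newton's law along these paths produces the transport terms in \eqref{eq:NS}, together with a turbulent pressure which maintains incompressibility \cite{MR}. Our $\phi$ is a horizontal current whose direction or speed changes with depth, as in an Ekman spiral. The term $\sigma\theta e_3\,\dd\widetilde\beta$ is a fluctuation of the buoyancy. In the hydrostatic limit it gives the non-isothermal balance $\partial_3\widetilde P_1+\sigma\theta=0$ of \cite{AHHS}.

In \cite[Section 2]{AHHS} the noise coefficients vary on a length scale much larger than the depth, and so lose their dependence on $x_3$ in the limit. If they vary on the scale of the depth, that dependence remains. Ignoring the pressure, the noise then multiplies a horizontal wave $e^{ik\cdot x_\h}$ by $e^{ia\,k\cdot\phi(x_3)\beta_t}$. It thus converts horizontal variations into fast vertical oscillations, on which the viscosity acts. This is shear dispersion, a classical explanation of horizontal mixing in the ocean \cite{YRG}.

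\section{Local and global well-posedness}\label{s:results}

\subsection{Helmholtz projection and reformulation}
Let $\mathbb L^2$ be the space of divergence-free fields in $L^2(\Dom;\R^3)$ with zero normal trace, and let $\mathbb P$ be the orthogonal projection onto it. For $U=(u,\theta)$ we use the spaces
\[
H=\mathbb L^2\times L^2(\Dom),\qquad V=\{U\in H\cap H^1:U|_\Gamma=0\},\qquad\|U\|_V=\|\nabla U\|.
\]
Let $A$ be the self-adjoint operator on $H$ associated with the form $(\nabla U,\nabla U')$ on $V$. Set $F=(\mathbb Pf,q)$ and
\begin{align*}
\LL U&=\big(\mathbb P[(\phi\cdot\nabla)u],(\phi\cdot\nabla)\theta\big),&
\langle\mathcal B(U),U'\rangle&=(u\otimes U,\nabla U'),\\
\mathcal CU&=-\big(\mathbb P[k_0e_3\times u+g\theta e_3],0\big),&
\mathcal GU&=-\big(\sigma\mathbb P[\theta e_3],0\big).
\end{align*}
The operators $A,\LL,\mathcal C,\mathcal G$ commute with horizontal translations, and hence with $J=(1-\Delta_\h)^{1/2}$. We work in the Gelfand triple
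\[
\VV=J^{-1}V\hookrightarrow\HH=J^{-1}H\hookrightarrow\VV^*=J^{-1}V^*,
\]
and write
\[
Y=\|U\|_\HH^2=\|U\|^2+\|\nabla_\h U\|^2,\qquad D=\|U\|_\VV^2=\|\nabla U\|^2+\|\nabla\nabla_\h U\|^2 .
\]
Note that $H\hookrightarrow\VV^*$. Since $\phi$ is horizontal and depends only on $x_3$, the operator $\LL:\VV\to\HH$ is bounded, and for $U\in\VV$,
\begin{equation}\label{eq:skew}
(\LL U,U)_\HH=0,\qquad\langle\LL^2U,U\rangle_{\VV^*,\VV}=-\|\LL U\|_\HH^2 .
\end{equation}
The same identities hold in the triple $(V,H,V^*)$.

We let the intensity be a function $a=a(Y)$. By \eqref{eq:skew}, the differential of $Y$ has no $\dd\beta$ term, so this dependence produces no further Stratonovich correction. The It\^o form of \eqref{eq:NS} is therefore
\begin{equation}\label{eq:Ito}
\dd U=\Big[-\nu AU+\tfrac12a(Y)^2\LL^2U+\mathcal B(U)+\mathcal CU+F\Big]\dd t+a(Y)\LL U\,\dd\beta+\mathcal GU\,\dd\widetilde\beta .
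\end{equation}

\subsection{Main assumptions and definitions}

\begin{assumption}\label{a:basic}
The profile $\phi=(\phi^1(x_3),\phi^2(x_3),0)$ is Lipschitz, and $a:[0,\infty)\to[0,\infty)$ is locally Lipschitz. The datum $U_0$ belongs to $\HH$. The process $F$ is progressively measurable and bounded in $H$. We put
\[
K=1+\|U_0\|_\HH^2+\sup_{t,\omega}\|F\|^2 .
\]
\end{assumption}

The next condition says that every horizontal wave is sheared.

\begin{assumption}\label{a:shear}
There are $\alpha\in(0,1]$ and $C_0$ such that, for all $k\in\mathbb Z^2\setminus\{0\}$, $\lambda\in\R$ and $\delta\in(0,1]$,
\[
\big|\{z\in(0,h):|k\cdot\phi_\h(z)-\lambda|\le\delta\}\big|\le C_0|k|\delta^\alpha .
\]
\end{assumption}

It holds with $\alpha=\frac12$ for $\phi_\h=(\cos x_3,\sin x_3)$. It holds with $\alpha=1$ for the Couette profile $\phi_\h=x_3(1,\sqrt2)$, because $|k_1+\sqrt2k_2|\ge c/|k|$.

\begin{definition}
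A \emph{local strong solution} is a pair $(U,\tau)$, where $\tau$ is the increasing limit of stopping times $\tau_n$ and $U$ is adapted, has paths in $C([0,\tau_n];\HH)\cap L^2(0,\tau_n;\VV)$, and satisfies the integral form of \eqref{eq:Ito} on each $[0,\tau_n]$ with $U(0)=U_0$. It is \emph{maximal} if every local strong solution is a restriction of it, and \emph{global} if $\tau=\infty$.
\end{definition}

\subsection{Main results}

\begin{theorem}[Local existence and blow-up criterion]\label{t:local}
Under Assumption \ref{a:basic} there is a unique maximal strong solution $(U,\tau)$, and $\tau>0$. Almost surely,
\[
U\in L^8_{\rm loc}([0,\tau);L^4)\cap L^3_{\rm loc}([0,\tau);L^\infty),
\qquad\text{and}\qquad
\sup_{t<\tau}Y(t)=\infty\ \text{ on }\{\tau<\infty\}.
\]
\end{theorem}

In the next two theorems $m=128+1920/\alpha^2$. We have not tried to optimize this value. The constants $R_0,c,C$ are those of Proposition \ref{p:main}.

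\begin{theorem}[Constant intensity]\label{t:constant}
Let Assumptions \ref{a:basic} and \ref{a:shear} hold, and let $a\ge(R_0K^2)^m$ be constant. Then, for all $T>0$,
\[
\Prob(\tau\le T)\le C(1+T)\exp\big(-c\,a^{1/(2m)}\big).
\]
If $F=0$ for $t\ge T$, the same bound holds for $\Prob(\tau<\infty)$.
\end{theorem}

\begin{theorem}[Almost sure global existence]\label{t:as}
Let Assumptions \ref{a:basic} and \ref{a:shear} hold. Suppose that $a(y)=y^m$ for $y\ge y_0$, where $y_0\ge0$ is arbitrary. Then $\tau=\infty$ almost surely. Moreover, for all $T>0$ and $R\ge\max(y_0,R_0K^2)$,
\[
\Prob\Big(\sup_{t\le T}Y(t)\ge4R\Big)\le C(1+T)e^{-c\sqrt R}.
\]
\end{theorem}

In these results the noise, when active, is strong enough to damp all horizontal variations. In a thin layer a weak noise is enough, and the three-dimensional nonlinear dynamics survive. Fix $\kappa>0$ and consider on $\Tor^2\times(0,1)$ the viscous primitive equations
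\begin{equation}\label{eq:PE}
\begin{gathered}
\partial_tv-\kappa\Delta_\h v-\partial_z^2v+(v\cdot\nabla_\h)v+w\,\partial_zv+\nabla_\h p=0,\qquad\partial_zp=0,\qquad\dv_\h v+\partial_zw=0,\\
(v,w)|_{z=0}=0,\qquad(\partial_zv,w)|_{z=1}=0 .
\end{gathered}
\end{equation}
Let $(v_0,w_0)$ be smooth and divergence free, and let it satisfy these boundary conditions. Denote by $(v,w)$ the global strong solution with this datum. In \eqref{eq:NS} take $\Gamma=\{x_3=0\}$, $\theta_0=k_0=0$, $F=0$, $a=1$ and
\begin{equation}\label{eq:thin}
h=\eps,\quad\nu=\eps^2,\quad\phi=\phi_N=2\sqrt\kappa\,\Big(\cos\frac{Nx_3}\eps,\sin\frac{Nx_3}\eps,0\Big),\quad u_0=(v_0,\eps w_0)\Big(x_\h,\frac{x_3}\eps\Big).
\end{equation}
Let $(u^N,\tau_N)$ be the maximal strong solution, for $N\in\mathbb N$.

\begin{theorem}[Hydrostatic limit with isotropic viscosity]\label{t:thin}
There are $\eps_0,C>0$, depending only on $\kappa$ and $v_0$, with the following property. For each $\eps\le\eps_0$ there is almost surely an $N_0$ such that, for all $N\ge N_0$, we have $\tau_N=\infty$ and
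\[
\int_0^\infty\!\!\int_{\Tor^2\times(0,1)}\big|u^N_\h(t,x_\h,\eps z)-v(t,x_\h,z)\big|^2\,\dd x_\h\dd z\,\dd t\le C\eps^4 .
\]
\end{theorem}

The Reynolds number based on the depth in \eqref{eq:thin} is of order $1/\eps$, so this is a large-data result.

\begin{remark}[Periodic boundary conditions and smoothness]\label{r:periodic}
Theorems \ref{t:local}--\ref{t:as} hold with the same proofs for mean-zero fields on $\Tor^2\times(\R/h\mathbb Z)$ and periodic $\phi$. Suppose in addition that $\phi$ is smooth, $U_0\in H^s$ and $F$ is bounded in $H^{s-1}$, for an integer $s\ge2$. Then $U\in C([0,\tau);H^s)$, as we now show.

The symmetric part of $\LL$ in $H^s$ has order zero. Hence
\[
\|\LL U\|_{H^s}^2+\langle\LL^2U,U\rangle_{H^s}\le C\|U\|_{H^{s+1}}\|U\|_{H^s},
\]
and the local theory of Section \ref{s:proofs} applies in the triple $(H^{s+1},H^s,H^{s-1})$. Since $\|u\otimes U\|_{H^s}\le C\|U\|_{L^\infty}\|U\|_{H^s}$, the process $Z=1+\|U\|_{H^s}^2$ satisfies
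\[
\dd Z+\nu\|\nabla U\|_{H^s}^2\,\dd t\le\lambda Z\,\dd t+\dd(\text{local martingale}),\qquad\lambda=C_{s,F}\big(1+a^4+\|U\|_{L^\infty}^2\big).
\]
Multiply by $\exp(-\int_0^t\lambda)$. As nonnegative local supermartingales are almost surely bounded, $Z$ and the dissipation stay finite as long as $\int\lambda\,\dd t$ does. By Theorem \ref{t:local}, this is the case on every compact subinterval of $[0,\tau)$.
\end{remark}

\begin{remark}[Scope]
Our results say nothing about the deterministic equations. They do not cover noise of Lie type, which has an additional stretching term. At a no-slip wall we do not claim more normal regularity than $U\in L^2_t\VV$. Theorem \ref{t:thin} gives no bound for $N_0$ in terms of $\eps$.
\end{remark}

\section{Proof of Theorems \ref{t:local}--\ref{t:as}}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:local}}
We use the following special case of \cite[Theorem 3.3]{AV}. In a Gelfand triple $(\VV,\HH,\VV^*)$ consider
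\[
\dd U+A_0(U)U\,\dd t=(\Phi(U)+F)\,\dd t+B_0(U)U\,\dd W,
\]
where $W$ is a Brownian motion in $\R^2$ and $F$ is progressively measurable with paths in $L^2_{\rm loc}([0,\infty);\VV^*)$. Assume the following.
\begin{itemize}
\item The maps $A_0:\HH\to L(\VV,\VV^*)$ and $B_0:\HH\to L(\VV,\HH^2)$ are Lipschitz on bounded sets.
\item $\langle A_0(U')U,U\rangle-\frac12\|B_0(U')U\|_{\HH^2}^2\ge c\|U\|_\VV^2-C\|U\|_\HH^2$, uniformly for $U'$ in bounded sets.
\item $\Phi(0)=0$ and $\|\Phi(U)-\Phi(U')\|_{\VV^*}\le C(1+\|U\|_s+\|U'\|_s)\|U-U'\|_s$, where $\|\cdot\|_s$ is the norm of $[\HH,\VV]_s$ for some $s\in(0,\frac12]$.
\end{itemize}
Then each $U_0\in\HH$ gives a unique maximal solution $(U,\tau)$ with $\tau>0$, and
\begin{equation}\label{eq:criterion}
\Prob\Big(\tau<\infty,\ \sup_{t<\tau}\|U\|_\HH^2+\int_0^\tau\|U\|_\VV^2\,\dd t<\infty\Big)=0 .
\end{equation}

\begin{lemma}\label{l:product}
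For functions $\varphi,\psi$ on $\Dom$,
\[
\|J(\varphi\psi)\|\le C\|J\varphi\|_{H^{1/3}}\|J\psi\|_{H^{1/3}},\qquad\|\varphi\|_{L^4}\le C\|J\varphi\|_{H^{1/4}},\qquad\|\varphi\|_{L^\infty}\le C\|J\varphi\|_{H^{2/3}} .
\]
\end{lemma}

\begin{proof}
Expand in Fourier series in $x_\h$ and in cosines in $x_3$. For $\frac1{12}\le s\le1$ this shows that $\|J\varphi\|_{H^s}$ controls the norm of $H^{13/12}_\h H^{s-1/12}_z$, and also that of $H^1_\h H^s_z$. We have $H^{13/12}(\Tor^2)\subset L^\infty$, $H^1(\Tor^2)\subset L^4$, $H^{1/4}(0,h)\subset L^4$ and $H^{7/12}(0,h)\subset L^\infty$. This gives the last two inequalities, and also
\[
\|\varphi\|_{L^\infty_\h L^4_z}+\|\nabla_\h\varphi\|_{L^2_\h L^4_z}\le C\|J\varphi\|_{H^{1/3}} .
\]
The first inequality follows from the product rule and H\"older's inequality.
\end{proof}

Now take
\[
A_0(U')=\nu A-\tfrac12a(\|U'\|_\HH^2)^2\LL^2,\qquad B_0(U')=\big(a(\|U'\|_\HH^2)\LL,\ \mathcal G\big),\qquad\Phi=\mathcal B+\mathcal C.
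\]
Coercivity follows from \eqref{eq:skew} and the boundedness of $\mathcal G$ on $\HH$. By interpolation, $J$ maps $[\HH,\VV]_s$ into $H^s$. So Lemma \ref{l:product} gives the condition on $\Phi$ with $s=\frac13$, and moreover
\begin{equation}\label{eq:B}
\|\mathcal B(U)\|_{\VV^*}\le CY^{2/3}D^{1/3},\qquad\|U\|_{L^4}\le CY^{3/8}D^{1/8},\qquad\|U\|_{L^\infty}\le CY^{1/6}D^{1/3}.
\end{equation}
This proves existence, uniqueness and the integrability assertions. For $R\ge1$ define
\[
\eta_R=\inf\{t<\tau:Y(t)\ge4R\},\qquad\inf\emptyset=\infty .
\]
Inequality \eqref{eq:Y} below shows that $\E\int_0^{T\wedge\tau\wedge\eta_R}D\,\dd t<\infty$ for every $T$. By \eqref{eq:criterion}, we get $\eta_R<\tau$ almost surely on $\{\tau<\infty\}$, for every integer $R$. This is the blow-up criterion. \qed

\subsection{Proof of Theorems \ref{t:constant} and \ref{t:as}}
Both follow from the next result, which is proved in Section \ref{s:tail}.

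\begin{proposition}[Tail estimate]\label{p:main}
Let Assumptions \ref{a:basic} and \ref{a:shear} hold. There are $R_0\ge4^m$ and $c,C>0$ with the following property. Suppose that $R\ge R_0K^2$ and that, for some $a_0$,
\begin{equation}\label{eq:a}
R^m\le a_0\le a(y)\le Ra_0\qquad\text{for all }y\in[R,4R].
\end{equation}
Then $\Prob(\eta_R\le T)\le C(1+T)e^{-c\sqrt R}$ for all $T>0$. If $F=0$ for $t\ge T$, the same bound holds for $\Prob(\eta_R<\infty)$.
\end{proposition}

By Theorem \ref{t:local}, $\eta_R\le\tau$ almost surely. For Theorem \ref{t:constant} take $a_0=a$ and $R=a^{1/m}$. For Theorem \ref{t:as} take $a_0=R^m$. Then \eqref{eq:a} holds because $R\ge4^m$, which gives the stated bound. Letting $R\to\infty$ shows that $\Prob(\tau\le T)=0$ for every $T$. \qed

\section{Basic estimates}\label{s:basic}

\begin{lemma}\label{l:basic}
Under Assumption \ref{a:basic}, the following hold on $[0,\tau)$ with a constant $C$ independent of $a$ and of $\phi$:
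\begin{align}
\dd Y+\nu D\,\dd t&\le C\big(Y+Y^4+\|F\|^2\big)\dd t+\dd M,\label{eq:Y}\\
\tfrac{\dd}{\dd t}\|\theta\|^2+\nu\|\nabla\theta\|^2&\le C\|F\|^2,\label{eq:theta}\\
\dd\|u\|^2+\nu\|\nabla u\|^2\dd t&\le C\big(\|\theta\|^2+\|F\|^2\big)\dd t+\dd M^0 .\label{eq:u}
\end{align}
Here $M,M^0$ are continuous local martingales with $\dd[M]\le CY^2\dd t$ and $\dd[M^0]\le C\|\theta\|^2\|u\|^2\dd t$. They vanish if $\theta=0$.
\end{lemma}

\begin{proof}
Apply It\^o's formula to $\|U\|_\HH^2$. By \eqref{eq:skew}, the $\dd\beta$ term vanishes and the two terms containing $a^2$ cancel. Thus
\[
\dd Y+2\nu D\,\dd t=\Big[2\langle\mathcal B(U)+\mathcal CU+F,U\rangle_{\VV^*,\VV}+\|\mathcal GU\|_\HH^2\Big]\dd t+2(\mathcal GU,U)_\HH\,\dd\widetilde\beta .
\]
By \eqref{eq:B}, the nonlinear term is at most $CY^{2/3}D^{5/6}\le\frac\nu2D+CY^4$. The force contributes at most $C\|F\|D^{1/2}$, and the remaining drift terms at most $CY$. This gives \eqref{eq:Y}.

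The same computation in $(V,H,V^*)$, for each component separately, gives \eqref{eq:theta} and \eqref{eq:u}. There the nonlinear and Coriolis terms vanish, and one uses Poincar\'e's inequality.
\end{proof}

\begin{lemma}\label{l:energy}
If $R\ge R_0K^2$ with $R_0$ large enough, then
\[
\Prob\Big(\sup_{t\le T\wedge\eta_R}\|U(t)\|^2>\frac R2\Big)\le C(1+T)e^{-c\sqrt R}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:theta}, $\|\theta\|^2\le CK\le R/4$. Put $y=c_0\|u\|^2/K$. If $c_0\in(0,1]$ is small enough, then \eqref{eq:u}, Poincar\'e's inequality and It\^o's formula show that the drift of $e^y$ is at most $e^y(C-cy)\le C'$.

Hence $e^y+C'(T-t)$, stopped at $\eta_R$, is a nonnegative supermartingale on $[0,T]$, and $y(0)\le1$. The maximal inequality gives
\[
\Prob\Big(\sup_{t\le T\wedge\eta_R}\|u\|^2\ge\frac R4\Big)\le(e+C'T)\,e^{-c_0R/(4K)} .
\]
It remains to note that $R/K\ge\sqrt R$.
\end{proof}

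\section{The main intermediate estimate}\label{s:inter}
In this section Assumptions \ref{a:basic} and \ref{a:shear} are in force. We prove that the horizontal gradient is small on average over a very short time interval.

\begin{lemma}[Enhanced dissipation]\label{l:main}
Let $R\ge K$ satisfy \eqref{eq:a}, and let $I\subset\R_+$ be a deterministic closed interval of length $R^{-4}$. Let $\Omega_I$ be the event that
\[
I\subset[0,\tau),\qquad R\le Y\le4R\ \text{ on }I,\qquad\int_ID\,\dd t\le\frac{5R}\nu .
\]
Then, outside an event of probability at most $Ce^{-R}$,
\[
\int_I\|\nabla_\h U\|^2\,\dd t\le CR^{-5}\qquad\text{on }\Omega_I .
\]
\end{lemma}

\subsection{Horizontal Fourier modes}
Write $U=\frac1{2\pi}\sum_kU_k(x_3)e^{ik\cdot x_\h}$, and fix $k\ne0$. The coefficient $U_k$ lies in the complex Hilbert space
\[
H_k=\big\{X=(\xi,\vartheta)\in L^2(0,h;\mathbb C^3\times\mathbb C):\ ik\cdot\xi_\h+\partial_3\xi^3=0,\ \ \xi^3(0)=\xi^3(h)=0\big\}.
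\]
Let $V_k\subset H_k$ be the corresponding part of $V$, with norm $\|\nabla X\|^2=\|\partial_3X\|^2+|k|^2\|X\|^2$. Then $\|X\|\le\|\nabla X\|$ and $\|X\|_{L^\infty}\le C\|\nabla X\|$.

Put $p=k\cdot\phi_\h$. On $H_k$ we have $\LL=iS$, where $SX$ is the orthogonal projection of $pX$ onto $H_k$. The operator $S$ is self-adjoint, and its norm is at most $C|k|$.

For $\Lambda\ge1$, let $\Pi_\Lambda$ be the spectral projection of $A|_{H_k}$ onto $[0,\Lambda]$. Then
\begin{equation}\label{eq:Pi}
\|(1-\Pi_\Lambda)X\|\le\Lambda^{-1/2}\|\nabla X\|,\qquad\operatorname{rank}\Pi_\Lambda\le C\Lambda^{1/2}.
\end{equation}
The second bound follows from the min--max principle, by comparison with the Neumann Laplacian on $(0,h)$.

\subsection{Spectral estimate for the noise operator}

\begin{lemma}\label{l:spectral}
Let $\mathsf E$ be the spectral projection of $S$ onto an interval of length $\gamma\le1$. Then
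\[
\|\mathsf EX\|^2\le C|k|\gamma^{\alpha^2/8}\|\nabla X\|^2\qquad\text{for all }X\in V_k .
\]
\end{lemma}

\begin{proof}
Let $\lambda$ be the midpoint of the interval. Let $Z=(\xi,\vartheta)$ be a unit vector in the range of $\mathsf E$, so that $\|(S-\lambda)Z\|\le\gamma$. Since $|(X,Z)|\le C\|\nabla X\|\|Z\|_{L^1}$, it suffices to prove that
\begin{equation}\label{eq:L1}
\|Z\|_{L^1}^2\le C|k|\gamma^{\alpha^2/8}.
\end{equation}

Let $N_\delta=\{|p-\lambda|\le\delta\}$. Take $\delta=\gamma^{1/2}$ and set
\[
r=\max\Big(-1,\min\Big(\frac{p-\lambda}\delta,1\Big)\Big),\qquad\widetilde Z=rZ+r'\xi^3\Big(\frac{ik}{|k|^2},0,0\Big).
\]
The last term has only horizontal velocity components. It cancels the divergence $r'\xi^3$ of $r\xi$, so $\widetilde Z\in H_k$. We have $|r'|\le C|k|\delta^{-1}\mathbf 1_{N_\delta}$ almost everywhere, and hence $\|\widetilde Z\|\le C/\delta$. Also $\|\partial_3\xi^3\|\le|k|$, which gives $\|\xi^3\|_{L^\infty}^2\le C|k|$.

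Since $\widetilde Z\in H_k$, we have $((p-\lambda)Z,\widetilde Z)=((S-\lambda)Z,\widetilde Z)$. Therefore, by Assumption \ref{a:shear},
\[
\int_0^h(p-\lambda)r|Z|^2\le\frac{C\gamma}\delta+C\int_{N_\delta}|\xi^3||Z|\le C\gamma^{1/2}+C|k|^{1/2}|N_\delta|^{1/2}\le C|k|\gamma^{\alpha/4}.
\]
The function $(p-\lambda)r$ is nonnegative, and it equals $|p-\lambda|$ outside $N_\delta$. With $\delta_1=\gamma^{\alpha/8}\ge\delta$ we obtain
\[
\int_{N_{\delta_1}^c}|Z|^2\le C|k|\gamma^{\alpha/8},\qquad|N_{\delta_1}|\le C|k|\gamma^{\alpha^2/8}.
\]
The Cauchy--Schwarz inequality on $N_{\delta_1}$ and on its complement gives \eqref{eq:L1}.
\end{proof}

\subsection{Time averages which almost commute with the noise}
For $X,X'\in H_k$, let $X\otimes X'$ be the operator $(\cdot,X')X$. We write $|\cdot|$ for the Hilbert--Schmidt norm. On the space of Hilbert--Schmidt operators, the map $\rho\mapsto[S,\rho]$ is self-adjoint and has norm at most $C|k|$.

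\begin{lemma}\label{l:average}
Let $X\in L^2(I;V_k)$, $\rho=\int_IX\otimes X\,\dd t$ and $\Sigma=\int_I\|\nabla X\|^2\dd t$. For all $\Lambda_1,\Lambda\ge1$ and $\gamma\in(0,1]$,
\begin{align}
\int_I\|X\|^2\dd t&\le\Lambda_1^{-1}\Sigma+C\Lambda_1^{1/4}|\rho|,\label{eq:av1}\\
|\rho|^2&\le\gamma^{-2}\big|[S,\rho]\big|^2+C|k|\gamma^{\alpha^2/8}\Sigma^2,\label{eq:av2}\\
\big|[S,\rho]\big|^2&\le\Sigma\,\big|\Pi_\Lambda[S,[S,\rho]]\Pi_\Lambda\big|+C|k|^2\Lambda^{-1/2}\Sigma^2 .\label{eq:av3}
\end{align}
\end{lemma}

\begin{proof}
Note that $|\rho|\le\tr\rho=\int_I\|X\|^2\dd t\le\Sigma$. We have $\tr(\Pi_{\Lambda_1}\rho)\le(\operatorname{rank}\Pi_{\Lambda_1})^{1/2}|\rho|$, so \eqref{eq:av1} follows from \eqref{eq:Pi}.

For \eqref{eq:av2}, let $\mathsf E_j$ be the spectral projection of $S$ onto $[j\gamma,(j+1)\gamma)$. Put $\rho_{jl}=\mathsf E_j\rho\mathsf E_l$ and $\mu_j=\int_I\|\mathsf E_jX\|^2\dd t$. The blocks $\rho_{jl}$ are mutually orthogonal, and so are the blocks $[S,\rho_{jl}]$ of $[S,\rho]$. On the range of $\mathsf E_j$, the operator $S$ differs from $(j+\frac12)\gamma$ by at most $\gamma/2$. Hence
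\[
\big|[S,\rho_{jl}]\big|\ge(|j-l|-1)\gamma\,|\rho_{jl}| .
\]
The blocks with $|j-l|\ge2$ thus contribute at most $\gamma^{-2}|[S,\rho]|^2$ to $|\rho|^2$. For the others we use $|\rho_{jl}|^2\le\mu_j\mu_l$. They contribute at most $3\Sigma\max_j\mu_j$, and Lemma \ref{l:spectral} bounds $\mu_j$.

For \eqref{eq:av3}, write $\Pi=\Pi_\Lambda$. By \eqref{eq:Pi}, $|\rho-\Pi\rho\Pi|\le2\Lambda^{-1/2}\Sigma$. It remains to use the identity
\[
\big|[S,\rho]\big|^2=\big\langle\Pi[S,[S,\rho]]\Pi,\rho\big\rangle+\big\langle[S,[S,\rho]],\rho-\Pi\rho\Pi\big\rangle .\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{l:main}}
Set
\[
n=480/\alpha^2,\qquad\gamma=R^{-n},\qquad\Lambda_1=R^{20},\qquad\Lambda=R^{4n+140},\qquad\Pi=\Pi_\Lambda .
\]
Note that $m=4n+128$. Fix $k$ with $0<|k|\le R^3$. We apply Lemma \ref{l:average} to $X=a(Y)U_k/a_0$. On $\Omega_I$, condition \eqref{eq:a} gives $\|U_k\|\le\|X\|$ and $\Sigma\le CR^3$.

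\emph{Step 1: It\^o's formula.} Put $\mathcal N=-\nu AU+\mathcal B(U)+\mathcal CU+F$ and $Q=U_k\otimes U_k$. The finite-dimensional process $\Pi U_k$ satisfies
\[
\dd\Pi U_k=\Pi\big(\mathcal N_k-\tfrac12a^2S^2U_k\big)\dd t+ia\,\Pi SU_k\,\dd\beta+\Pi(\mathcal GU)_k\,\dd\widetilde\beta .
\]
Since $S^2Q+QS^2-2SQS=[S,[S,Q]]$, it follows that
\begin{equation}\label{eq:Q}
\dd(\Pi Q\Pi)=-\tfrac12a^2\,\Pi[S,[S,Q]]\Pi\,\dd t+\mathcal R\,\dd t+\dd\mathcal M,
\end{equation}
where
\begin{align*}
\mathcal R&=\Pi\mathcal N_k\otimes\Pi U_k+\Pi U_k\otimes\Pi\mathcal N_k+\Pi(\mathcal GU)_k\otimes\Pi(\mathcal GU)_k,\\
\dd\mathcal M&=ia\,\Pi[S,Q]\Pi\,\dd\beta+\Pi\big((\mathcal GU)_k\otimes U_k+U_k\otimes(\mathcal GU)_k\big)\Pi\,\dd\widetilde\beta .
\end{align*}
We have $\|\Pi\mathcal N_k\|\le\Lambda^{1/2}\|\mathcal N\|_{V^*}$. By \eqref{eq:B}, $\|\mathcal N\|_{V^*}\le C(R+D)$ when $Y\le4R$. Hence
\[
\int_I|\mathcal R|\,\dd t\le C\Lambda^{1/2}R^2\qquad\text{on }\Omega_I .
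\]

\emph{Step 2: The martingale.} Multiply the integrands of $\mathcal M$ by the indicator of $\{t<\tau,\ R\le Y\le4R\}$. On $\Omega_I$ this does not change the increment $\mathcal M_I$ of $\mathcal M$ over $I$. The new integrands have norm at most $Ca_0R^5$. They take values in a real Hilbert space of dimension at most $C\Lambda$, and each coordinate has quadratic variation at most $Ca_0^2R^6$ over $I$.

Apply \eqref{eq:mart} to each coordinate with $\lambda=a_0R^4$. Outside an event of probability $C\Lambda e^{-cR^2}$, we get $|\mathcal M_I|\le C\Lambda^{1/2}a_0R^4$ on $\Omega_I$. Summed over the $CR^6$ values of $k$, these probabilities are at most $Ce^{-R}$. From now on we work on $\Omega_I$, outside these events.

\emph{Step 3: Conclusion.} Integrate \eqref{eq:Q} over $I$. Since $\int_Ia^2Q\,\dd t=a_0^2\rho$ and $|Q|\le4R$,
\[
\big|\Pi[S,[S,\rho]]\Pi\big|\le\frac{C\Lambda^{1/2}R^4}{a_0}\le CR^{-2n-54}.
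\]
Now \eqref{eq:av3}, \eqref{eq:av2} and \eqref{eq:av1} give, in turn,
\[
\big|[S,\rho]\big|^2\le CR^{-2n-51},\qquad|\rho|^2\le CR^{-51},\qquad\int_I\|U_k\|^2\dd t\le CR^{-17}.
\]
Therefore
\[
\int_I\|\nabla_\h U\|^2\dd t\le CR^{-17}\sum_{0<|k|\le R^3}|k|^2+R^{-6}\int_ID\,\dd t\le CR^{-5}.\qquad\qed
\]

\section{Proof of Proposition \ref{p:main}}\label{s:tail}
Write $\eta=\eta_R$ and $\delta=R^{-4}$. The constant $R_0$ will be enlarged finitely many times.

\emph{Step 1: Finite times.} Cover $[0,T]$ by the intervals $I_j=[j\delta,(j+1)\delta]$. There are at most $(1+T)R^4$ of them. We discard the following events:
\begin{itemize}
\item the event of Lemma \ref{l:energy};
\item for each $j$, the exceptional event of Lemma \ref{l:main} for $I_j$;
\item for each $j$, the event that $|M_{t\wedge\eta}-M_{j\delta\wedge\eta}|>1$ for some $t\in I_j$.
\end{itemize}
The stopped martingale has quadratic variation at most $CR^{-2}$ over $I_j$. By \eqref{eq:mart}, each event of the third kind has probability at most $2e^{-cR^2}$. The total discarded probability is thus at most $C(1+T)e^{-c\sqrt R}$.

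We claim that $\eta>T$ on the remaining event. There, \eqref{eq:Y} gives
\begin{equation}\label{eq:slow}
Y(t)+\nu\int_s^tD\le Y(s)+C\qquad\text{whenever }s\le t\le T\wedge\eta\text{ and }t-s\le2\delta .
\end{equation}
Suppose that $\eta\le T$. Then $Y(\eta)=4R$, while $Y(0)\le R$. For large $R_0$, \eqref{eq:slow} shows that $\eta>2\delta$ and that $Y\ge R$ on $[\eta-2\delta,\eta]$. This interval contains some $I_j$. By \eqref{eq:slow} again, $\Omega_{I_j}$ occurs. On $I_j$ we have $\|U\|^2\le R/2$, and hence $\|\nabla_\h U\|^2\ge R/2$. Lemma \ref{l:main} now gives
\[
\tfrac12R^{-3}\le\int_{I_j}\|\nabla_\h U\|^2\dd t\le CR^{-5}.
\]
This is false for large $R_0$, which proves the claim.

\emph{Step 2: Infinite times.} Let $F=0$ for $t\ge T$. By \eqref{eq:theta} and \eqref{eq:u}, for a large constant $C_1$ the process $\mathcal E=\|u\|^2+C_1\|\theta\|^2$ satisfies
\[
\dd\mathcal E+c\|\nabla U\|^2\dd t\le\dd M^0\qquad\text{on }[T,\eta).
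\]
Both $\mathcal E$ and $Y$ are at most $C\|\nabla U\|^2$. Multiplying by $e^{c'(t-T)}$ with $c'$ small, and taking expectations, we get
\[
\E\int_{T\wedge\eta}^\eta e^{c'(t-T)}Y\,\dd t\le CR .
\]
On $[T,\eta)$, inequality \eqref{eq:Y} gives $\dd Y\le CR^3Y\dd t+\dd M$. Apply the product rule to $(t-T)Y$ and use the last display. We find that $\E[(t\wedge\eta-T)_+Y(t\wedge\eta)]\le CR^4$ for all $t$. Since $Y(\eta)=4R$ when $\eta<\infty$,
\[
\Prob(T+L<\eta<\infty)\le\frac{CR^3}L\qquad\text{for all }L>0 .
\]
Add the bound of Step 1 for $\Prob(\eta\le T+L)$, and choose $L=e^{c\sqrt R/2}$. This proves the second assertion, with a smaller $c$. \qed

\section{The hydrostatic limit}\label{s:thin}
In this section we prove Theorem \ref{t:thin}. The temperature vanishes, and $H,V,\HH,\VV$ denote the velocity parts of these spaces. As $N\to\infty$, the solution $u^N$ will converge to the solution $\bar u$ of the deterministic problem
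\begin{equation}\label{eq:mid}
(\partial_t\bar u+(\bar u\cdot\nabla)\bar u,\varphi)+\eps^2(\nabla\bar u,\nabla\varphi)+\kappa(\nabla_\h\bar u_\h,\nabla_\h\varphi_\h)=0\quad\text{for all }\varphi\in V,\qquad\bar u(0)=u_0 .
\end{equation}
We first compare $\bar u$ with the solution of \eqref{eq:PE}.

\subsection{Tangential regularity for the primitive equations}
By \cite{KZ,HK}, problem \eqref{eq:PE} has a unique global strong solution. By \cite{HK}, it decays exponentially, so that
\[
v\in L^\infty(\R_+;H^1)\cap L^2(\R_+;H^2).
\]
These papers use equal viscosities, a case to which one reduces by rescaling $z$. Put $u^0=(v,w)$. We claim that, for every integer $s\ge0$,
\begin{equation}\label{eq:PEreg}
J^sv\in L^\infty(\R_+;H^1)\cap L^2(\R_+;H^1),\qquad\partial_tJ^sv\in L^2(\R_+;L^2).
\end{equation}

Let $X_s=\|J^sv\|^2$ and $D_s=\|\nabla J^sv\|^2$. We first show by induction that $X_s\in L^\infty(\R_+)$ and $D_s\in L^1(\R_+)$. This is known for $s\le1$, and also $D_0\in L^\infty(\R_+)$. Let $\partial^\gamma$ be a horizontal derivative of order $s\ge2$. In the energy identity for $\partial^\gamma v$, the remaining nonlinear terms are
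\[
\big((\partial^{\gamma_1}u^0\cdot\nabla)\partial^{\gamma_2}v,\partial^\gamma v\big),\qquad\gamma_1+\gamma_2=\gamma,\quad\gamma_1\neq0 .
\]
By Ladyzhenskaya's inequality on $\Tor^2$, horizontal derivatives of $v$ of order at most $s$ are bounded in $L^2_zL^4_\h$ by $C(X_sD_s)^{1/4}$.

If $\gamma_1=\gamma$, we use $\|\partial^\gamma u^0\|_{L^\infty_zL^2_\h}\le CD_s^{1/2}$ and $\|\nabla v\|_{L^2_zL^4_\h}\le C(D_0D_1)^{1/4}$. Otherwise we use
\[
\|\partial^{\gamma_1}v\|_{L^\infty_zL^2_\h}+\|\partial_z\partial^{\gamma_2}v\|\le CD_{s-1}^{1/2},\qquad\|\partial^{\gamma_1}w\|_{L^\infty_zL^4_\h}\le C(X_sD_s)^{1/4}.
\]
Young's inequality then gives
\[
\tfrac{\dd}{\dd t}X_s+cD_s\le C(D_0D_1+D_{s-1})X_s,
\]
and Gronwall's lemma closes the induction. The computation is justified by replacing one derivative with a horizontal difference quotient.

It follows that $J^s[(u^0\cdot\nabla)v]\in L^2(\R_+;L^2)$ for all $s$. Thus $J^sv$ solves the linear hydrostatic Stokes problem with a source in $L^2(\R_+;L^2)$. Testing with $\partial_tJ^sv$ gives \eqref{eq:PEreg}.

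\subsection{The deterministic comparison}

\begin{lemma}\label{l:mid}
For $\eps\le\eps_0(\kappa,v_0)$, problem \eqref{eq:mid} has a global solution $\bar u\in L^\infty(\R_+;\HH)\cap L^2(\R_+;\VV)$, and
\[
\int_0^\infty\|\bar u_\h(t,\cdot,\eps\,\cdot)-v(t)\|^2\,\dd t\le C(\kappa,v_0)\,\eps^4 .
\]
\end{lemma}

\begin{proof}
The local theory of Section \ref{s:proofs} applies with $J^2$ in place of $J$, because $H^2(\Tor^2)$ is an algebra. So it suffices to prove an a priori estimate at this level. In this proof, constants are independent of $\eps$.

Write $\bar u=(\hat v,\eps\hat w)(x_\h,x_3/\eps)$, and put $(\varphi,\psi)_\eps=(\varphi_\h,\psi_\h)+\eps^2(\varphi^3,\psi^3)$. On the unit layer, $\hat u=(\hat v,\hat w)$ satisfies
\[
(\partial_t\hat u+(\hat u\cdot\nabla)\hat u,\varphi)_\eps+\eps^2(\nabla_\h\hat u,\nabla_\h\varphi)_\eps+(\partial_z\hat u,\partial_z\varphi)_\eps+\kappa(\nabla_\h\hat v,\nabla_\h\varphi_\h)=0\qquad\text{for all }\varphi\in V .
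\]
For $\varphi\in V$ we have $\dv_\h\int_0^1\varphi_\h\,\dd z=0$, so the pressure in \eqref{eq:PE} drops out. Hence $u^0$ satisfies the same identity, with right-hand side
\[
\mathcal R(\varphi)=\eps^2\Big[-(\Delta_\h v,\varphi_\h)+\big(\partial_tw+(u^0\cdot\nabla)w-\eps^2\Delta_\h w,\varphi^3\big)+(\partial_zw,\partial_z\varphi^3)\Big].
\]

Let $Z=\hat u-u^0$, so that $Z(0)=0$. Write $|\cdot|_p$ for the norm of $L^p_zH^2_\h$, and set
\[
\mathcal E=|Z_\h|_2^2+\eps^2|Z^3|_2^2,\qquad\mathcal D=|\nabla Z_\h|_2^2+\eps^4|\nabla_\h Z^3|_2^2 .
\]
Since $\partial_zZ^3=-\dv_\h Z_\h$ and $Z$ vanishes at the bottom,
\[
|Z|_\infty+|\partial_zZ|_2\le C\mathcal D^{1/2}.
\]
Test the difference of the two identities with $J^4Z$. The viscous terms are at least $c\mathcal D$. Below, $\lambda$ denotes functions in $L^2(\R_+)$, independent of $\eps$, which are provided by \eqref{eq:PEreg}. We have $|\mathcal R(J^4Z)|\le\eps^2\lambda\mathcal D^{1/2}$.

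The algebra property bounds the cubic terms by a constant times
\[
|Z|_\infty|\nabla Z_\h|_2|Z_\h|_2+\eps^2|Z^3|_\infty|\partial_zZ^3|_2|Z^3|_2+\eps^2|Z_\h|_2|\nabla_\h Z^3|_2|Z^3|_\infty\le C\mathcal E^{1/2}\mathcal D .
\]
For the quadratic terms we note that
\[
|(u^0\cdot\nabla)Z_\h|_2+|(Z\cdot\nabla)u^0|_2+|w\,\partial_zZ^3|_2\le\lambda\mathcal D^{1/2},
\]
so these contribute at most $\lambda\mathcal E^{1/2}\mathcal D^{1/2}$. The only term left is $\eps^2(J^2[(v\cdot\nabla_\h)Z^3],J^2Z^3)$. After an integration by parts in its top-order part, it is at most
\[
C\eps^2\|v\|_{L^\infty_zH^4_\h}|Z^3|_2^2\le\lambda\mathcal E^{1/2}\mathcal D^{1/2}.
\]

Altogether,
\[
\tfrac{\dd}{\dd t}\mathcal E+c\mathcal D\le C\mathcal E^{1/2}\mathcal D+\lambda\,(\mathcal E^{1/2}+\eps^2)\,\mathcal D^{1/2}.
\]
As long as $C\mathcal E^{1/2}\le c/4$, this gives $\mathcal E'+\frac c2\mathcal D\le C\lambda^2(\mathcal E+\eps^4)$, and hence $\mathcal E+\int\mathcal D\le C\eps^4$. For small $\eps$, the restriction on $\mathcal E$ is therefore never violated. The lemma follows from \eqref{eq:criterion}, \eqref{eq:PEreg} and Poincar\'e's inequality.
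\end{proof}

\subsection{Proof of Theorem \ref{t:thin}}
Fix $\eps\le\eps_0$. From now on constants may depend on $\eps$, $\kappa$ and $v_0$, but not on $N$. Let $\LL_N$ be the noise operator associated with $\phi_N$.

\emph{Step 1: Pathwise bounds.} Choose $R\ge1$ with $\sup_t\|\bar u(t)\|_\HH^2\le R$. Let $Y_N=\|u^N\|_\HH^2$, and let $\eta_N\le\tau_N$ be the first time at which $Y_N=4R$. Since $\theta=0$, Lemma \ref{l:basic} contains no martingales. It shows that $u^N$ is bounded in $L^\infty(0,\eta_N;\HH)\cap L^2(0,\eta_N;\VV)$, and that
\begin{equation}\label{eq:decay}
Y_N'\le C\ \text{ on }[0,\eta_N),\qquad\int_{t\wedge\eta_N}^{\eta_N}Y_N\le Ce^{-ct}.
\end{equation}
So there is $\delta>0$ such that, if $\eta_N<\infty$, then $\eta_N\ge\delta$ and $Y_N\ge2R$ on $[\eta_N-\delta,\eta_N]$. By the second bound in \eqref{eq:decay}, there is a deterministic $T_*$ such that
\begin{equation}\label{eq:dich}
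\text{either }\eta_N\le T_*\quad\text{or}\quad\eta_N=\infty .
\end{equation}

\emph{Step 2: The noise terms.} Choose an orthonormal basis of $H$ consisting of eigenfunctions of $A$ with finitely many horizontal modes, and let $\varphi$ be one of them. An integration by parts in $x_3$ gives
\[
|(\LL_Nu,\varphi)|=|(u,(\phi_N\cdot\nabla)\varphi)|\le\frac{C_\varphi}N\|\nabla u\|\qquad\text{for }u\in V .
\]
So the martingale $\int_0^{\cdot\wedge\eta_N}(\LL_Nu^N,\varphi)\,\dd\beta$ has quadratic variation at most $C_\varphi N^{-2}$. This is summable in $N$. Hence, almost surely, the martingale tends to zero uniformly in time, for every basis element $\varphi$. We fix a sample point at which this happens.

Next put $b_N=(\phi_N\cdot\nabla)\varphi$ and $B_N=\int_0^{x_3}b_N$. The field $B_N$ tends to zero uniformly, together with its horizontal derivatives. Since
\[
(0,b_N^3)=\nabla B_N^3-(\nabla_\h B_N^3,0),
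\]
we get $\mathbb P(0,b_N^3)\to0$ in $L^2$. With $\Psi_N=B_{N,\h}-\frac{x_3}hB_{N,\h}|_{x_3=h}$, the field $(\partial_3\Psi_N,-\dv_\h\Psi_N)$ lies in $\mathbb L^2$ and differs from $(b_{N,\h},0)$ by $o(1)$. Thus
\[
\LL_N\varphi-(b_{N,\h},0)\to0\qquad\text{in }L^2 .
\]
Moreover, $\phi_{N,\h}\otimes\phi_{N,\h}$ converges weakly-$*$ to $2\kappa\,\mathrm{Id}$. Hence $\frac12(\LL_N\varphi,\LL_N\psi)\to\kappa(\nabla_\h\varphi_\h,\nabla_\h\psi_\h)$ for any two basis elements. As $\LL_N^2\varphi$ is bounded in $H$, we conclude that
\begin{equation}\label{eq:corr}
\tfrac12\LL_N^2\varphi\rightharpoonup\kappa\,\mathbb P(\Delta_\h\varphi_\h,0)\qquad\text{weakly in }H .
\end{equation}

\emph{Step 3: Passage to the limit.} Take any subsequence along which $\eta_N$ converges, say to $\eta_*\in[\delta,\infty]$, and let $T<\eta_*$. Apart from their martingale parts, which tend to zero, the functions $(u^N,\varphi)$ are equicontinuous on $[0,T]$. By the Arzel\`a--Ascoli theorem and a diagonal argument, all of them converge uniformly along a further subsequence. The bound in $L^2(0,T;\VV)$ controls the high modes in $L^2(0,T;\HH)$. So $u^N$ converges strongly in $L^2(0,T;\HH)$, to a limit in $L^\infty(0,T;\HH)\cap L^2(0,T;\VV)$.

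By \eqref{eq:corr}, this limit solves \eqref{eq:mid}. By \eqref{eq:B}, both it and $\bar u$ lie in $L^2(0,T;L^\infty)$. The $L^2$ energy estimate for their difference shows that they coincide.

If $\eta_*$ were finite, Step 1 would give $Y_N\ge2R$ on $[\eta_*-\frac34\delta,\eta_*-\frac14\delta]$ for large $N$. This contradicts the strong convergence, since $\|\bar u\|_\HH^2\le R$. Hence $\eta_N\to\infty$ along the whole sequence. By \eqref{eq:dich}, $\eta_N=\tau_N=\infty$ for all large $N$.

Finally, the convergence on bounded time intervals and \eqref{eq:decay} give $u^N\to\bar u$ in $L^2(\R_+\times\Dom)$. Together with Lemma \ref{l:mid}, this proves the theorem. \qed

\end{document}
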